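\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Assumption}[section]
\numberwithin{equation}{section}

\newcommand{\ud}{\mathrm{d}}
\newcommand{\Gb}{\overline{\Gamma}}
\newcommand{\de}{d_\varepsilon}
\newcommand{\op}{\mathrm{op}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Step}[1]{\medskip\noindent\textbf{#1}}

\title[Local limit theorem on hyperbolic groups]{Local limit theorem on
hyperbolic groups under the optimal moment condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 60B15, Secondary: 20F67, 60J50}
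\keywords{Random walk on hyperbolic group, local limit theorem, heavy tails,
Green function, spectral radius, boundary representation.}

\begin{document}

\begin{abstract}
  We prove that the transition probabilities of a symmetric irreducible random
  walk on a non-elementary hyperbolic group are asymptotic to
  $C\rho^n n^{-3/2}$ as soon as the step distribution has a finite moment of
  order $1/2$. For general step distributions this was known under
  superexponential tails. The order $1/2$ is optimal: the conclusion fails for
  a walk on the free group that has all moments of smaller order. The proof
  does not use Ancona's inequalities, which are false in this generality.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper, we find the exact order of moment that guarantees the
\textit{local limit theorem} for symmetric random walks on Gromov hyperbolic
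groups. The theorem is known when the jumps have superexponential tails. To our
knowledge, it has remained open for heavier tails, even for exponential ones.

To be precise, let $\Gamma$ be a non-elementary hyperbolic group with identity
$e$, word length $|\cdot|$ and Gromov boundary $\partial\Gamma$. Let $\mu$ be a
symmetric probability measure whose support generates $\Gamma$. We write $\mu^n$
for its convolution powers and
\begin{align*}
  \rho := \limsup_{n\to\infty}\mu^n(e)^{1/n}
\end{align*}
for its \textit{spectral radius}, which is also the norm of convolution by $\mu$
on $\ell^2(\Gamma)$. The walk is \textit{aperiodic} if $\mu^n(e)>0$ for some odd
$n$. Otherwise, each $g\in\Gamma$ is reached only at times of one parity.

The constant in the limit theorem is described by a measure on the boundary. A
probability measure $m$ on $\partial\Gamma$ is \textit{quasi-invariant} if all
its translates $gm$ are equivalent to $m$. In this case we set
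\begin{align*}
  \Phi_m(g) := \int_{\partial\Gamma}\Big(\frac{\ud\, gm}{\ud m}\Big)^{1/2}\ud m\in(0,1].
\end{align*}

\begin{assumption}[Moment of order $1/2$]\label{A:Moment}
  The measure $\mu$ satisfies
  \begin{align*}
    \sum_{g\in\Gamma}|g|^{1/2}\mu(g)<\infty.
  \end{align*}
\end{assumption}

Here is the main result.

\begin{theorem}\label{T:Main}
  Under Assumption~\ref{A:Moment}, the following statements hold.
  \begin{enumerate}
    \item There is exactly one quasi-invariant probability measure $m$ on
      $\partial\Gamma$ such that $\sum_g\mu(g)\Phi_m(g)=\rho$.
    \item There is a constant $\kappa\in(0,\infty)$ such that, if the walk is
      aperiodic, then for every $g\in\Gamma$,
      \begin{align}\label{E:LLT}
        \mu^n(g)\sim\kappa\,\Phi_m(g)\,\rho^n n^{-3/2}\quad\text{as $n\to\infty$.}
      \end{align}
      If the walk is periodic, \eqref{E:LLT} holds with $2\kappa$ in place of
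      $\kappa$, along the times whose parity allows the walk to reach $g$.
  \end{enumerate}
\end{theorem}

\begin{remark}
  In the aperiodic case we obtain the ratio limit
  $\mu^n(g)/\mu^n(e)\to\Phi_m(g)$. No regularity of the tails is required, and
  the mean length of a step may be infinite.
\end{remark}

The order $1/2$ cannot be replaced by a smaller one.

\begin{theorem}\label{T:Sharp}
  On the free group of rank two, there is a symmetric aperiodic probability
  measure $\mu$ with generating support such that
  $\sum_g|g|^\alpha\mu(g)<\infty$ for every $\alpha\in(0,1/2)$, and
  \begin{align*}
    \mu^n(e)=o\big(\rho^n n^{-2}\big)\quad\text{as $n\to\infty$.}
  \end{align*}
\end{theorem}

Let us explain informally where the two exponents come from. Put
$G=\sum_n(r/\rho)^n\mu^n$ and $\eta(r)=\sum_gG(g)^2$ for $r<1$. Up to harmless
factors, $\eta'$ equals $2\,G*G*G(e)$, which is a sum over triangles. A triangle
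in $\Gamma$ looks like a tripod. If $G$ factorizes at the center of the tripod,
then each leg is traveled twice and contributes a factor $\eta$. This suggests
\begin{align}\label{E:Heuristic}
  \eta'(r)\sim 2\Lambda\,\eta(r)^3,
\end{align}
so that $\eta$ blows up like $(1-r)^{-1/2}$, which corresponds to the exponent
$3/2$. The obstacle is that the walk can jump over the center. A jump of length
$\ell$ can do so in about $\ell$ positions. The contributions of these positions
turn out to be almost orthogonal, so that their sum has size $\ell^{1/2}$. This
accounts for Assumption~\ref{A:Moment}.

\begin{remark}\label{R:Method}
  In earlier work the factorization of $G$ comes from Ancona's inequalities
  \cite{Anc88}, which say that $G$ is multiplicative along geodesics up to
  constants. These can fail already for exponential tails
  \cite[Proposition~3.2]{Gou15}. We factorize $G$ only in Hilbert--Schmidt norm,
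  by commuting it with a Lipschitz function on $\Gamma\cup\partial\Gamma$. This
  is enough, because the trace of a product of three kernels is controlled by
  their Hilbert--Schmidt norms. We need no description of the Martin boundary
  and no thermodynamic formalism.
\end{remark}

The law \eqref{E:LLT} has a long history. On free groups it is due to Sawyer
\cite{Saw78} for radial walks, to Gerl and Woess \cite{GW86} for nearest
neighbor walks, and to Lalley \cite{Lal93} for finitely supported walks.
Gou\"ezel and Lalley \cite{GL13} treated symmetric finitely supported walks on
cocompact Fuchsian groups. Gou\"ezel extended their result to all non-elementary
hyperbolic groups \cite{Gou14}, and then to symmetric measures with
$\sum_gK^{|g|}\mu(g)<\infty$ for every $K>1$ \cite[Theorem~1.4]{Gou15}. The last
result is the closest to ours. Related theorems were proved by Ledrappier and
Lim \cite{LL21} for Brownian motion in negative curvature, and by Dussaule
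\cite{Dus22} for finitely supported walks on relatively hyperbolic groups.

Several ideas are borrowed. The passage from \eqref{E:Heuristic} to
\eqref{E:LLT} follows \cite{GL13,Gou14}. The measure $m$ is obtained by a
Patterson--Sullivan construction \cite{Sul79}. Its Brownian counterpart, with a
variational property like that in Theorem~\ref{T:Main}(1) and an associated
measure on triples, appears in \cite{LL21}. Our Lipschitz functions can be seen
as an averaged form of the barriers of \cite{Gou14}. Theorem~\ref{T:Sharp} uses
the mechanism found by Cartwright \cite{Car88} on $\mathbb{Z}^d*\mathbb{Z}^d$
(see also \cite{CG12}), with a heavy-tailed walk on $\mathbb{Z}$ in the role of
a high-dimensional lattice.

\medskip
We proceed in the following order. Section~\ref{S:Prelim} collects the facts
about $\Gamma$ and $G$ that we use. In Section~\ref{S:Shadow} we bound the mass
that $G^2$ can put in one direction. Section~\ref{S:Cut} contains the
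Hilbert--Schmidt estimate, and the measure $m$ is constructed in
Section~\ref{S:Measure}. Theorems~\ref{T:Main} and~\ref{T:Sharp} are proved in
Sections~\ref{S:Main} and~\ref{S:Sharp}. The proof of the almost orthogonality
statement, Lemma~\ref{L:Gram}, is postponed to Appendix~\ref{S:Gram}.

\section{Preliminary -- hyperbolic geometry and the Green function}\label{S:Prelim}

We write $d(x,y)=|x^{-1}y|$, and $[x,y]$ for the vertices of a geodesic from $x$
to $y$. The Gromov product is
$(x|y)_p=\frac12\big(d(p,x)+d(p,y)-d(x,y)\big)$, and $(x|y)=(x|y)_e$. The
following facts are standard; see \cite{GH90}, and \cite[Section~2]{Gou14} for
(H4).
\begin{enumerate}[(H1)]
  \item There is $\delta\ge1$ such that
    $(x|z)_p\ge\min\{(x|y)_p,(y|z)_p\}-\delta$ and
    $d(p,[x,y])\le(x|y)_p+\delta$. The vertices of $[p,x]$ and $[p,y]$ at a
    common distance $t\le(x|y)_p$ from $p$ are within $\delta$ of each other.
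  \item If $(x|y)_p\le M$, then the paths $[x,p]\cup[p,y]$ and $[x,y]$, run at
    unit speed and stopped at $y$, stay within $C_M$ of each other. Hence, for
    given $h$ and $t$, at most $C_M'$ points $p$ satisfy $(e|h)_p\le M$ and
    $|p|=t$. There are none if $t>|h|+M$.
  \item Call $p$ an $M$-center of a triple if the three Gromov products at $p$
    are at most $M$. For some $M_0$, every triple has an $M_0$-center. Any two
    $M$-centers of a triple are within $C_M$ of each other.
  \item There is an integer $k_0$ such that for all $x,y$ one can find $u$ with
    $|u|\le k_0$ and $|xuy|\ge|x|+|y|$.
  \item There are $\varepsilon>0$ and a metric $\de$ on $\Gamma$ with
    \begin{align*}
      \tfrac12e^{-\varepsilon(x|y)}\le\de(x,y)\le e^{-\varepsilon(x|y)}\quad\text{for $x\ne y$.}
    \end{align*}
    Its completion is the compact space $\Gb=\Gamma\cup\partial\Gamma$, on which
    $\Gamma$ acts by homeomorphisms. The boundary is infinite and every orbit in
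    it is dense.
\end{enumerate}
In particular, quasi-invariant measures on $\partial\Gamma$ have full support.

For a function $f$ on $\Gamma$ we write $f(x,y)=f(x^{-1}y)$. We denote by
$\|f\|$ its $\ell^2$ norm and by $\|f\|_\op$ the norm of the operator with kernel
$f(x,y)$. The latter is monotone on nonnegative functions, and
$\|f\|\le\|f\|_\op\le\|f\|_{\ell^1}$. We use two analytic properties of
hyperbolic groups.
\begin{enumerate}[(P1)]
  \item (Rapid decay \cite{Jol90,dlH88}.) There are $C,a>0$ such that
    $\|f\|_\op\le C(1+R)^a\|f\|$ whenever $f$ is supported in $\{|g|\le R\}$.
  \item (Temperedness \cite{Ada94,Kuh94,AD03}.) If $m$ is quasi-invariant on
    $\partial\Gamma$, then the unitary representation
    $\pi_m(g)v=(\ud\,gm/\ud m)^{1/2}\,v\circ g^{-1}$ on $L^2(m)$ satisfies
    $\|\pi_m(f)\|\le\|f\|_\op$ for all $f\in\ell^1(\Gamma)$.
\end{enumerate}

Assumption~\ref{A:Moment} is in force through Section~\ref{S:Main}. Put
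$\nu=\mu/\rho$, so that $\|\nu\|_\op=1$, and define
\begin{align*}
  G=G_r:=\sum_{n\ge0}r^n\nu^n,\qquad
  \eta=\eta(r):=\|G_r\|^2\ge1,\qquad
  N(f)^2:=\sum_g(1+|g|)f(g)^2.
\end{align*}
Convolution powers of $G$ are written $G^{*k}$. Unless we specify $r=1$, the
parameter ranges over $[1/2,1)$. The positive constants $c,C$ may change from
line to line, but they never depend on $r$.

Since $\Gamma$ is non-amenable, $G_1$ is finite \cite[Theorem~7.8]{Woe00}. The
total weight of the paths from $e$ stopped at their first visit to $x$ is
$G(x)/G(e)$. This gives
\begin{align}\label{E:Super}
  G(x)G(y)\le G_1(e)\,G(xy),
\end{align}
and, for every $h\ge0$ such that $h(g)=\sum_\gamma\nu(\gamma)h(g\gamma)$ for all $g$,
\begin{align}\label{E:Harmonic}
  G_1(x)\,h(x)\le G_1(e)\,h(e).
\end{align}
Since $G\ge G_{1/2}>0$, \eqref{E:Super} also yields the Harnack inequality
$G(ux)\ge c_uG(x)$.

\begin{lemma}\label{L:Pairs}
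  Let $f,f_1,f_2,f_3$ be nonnegative functions on $\Gamma$ and let $M\ge0$. Then
  \begin{gather}
    \sum_{(x|y)\le M}f(x,y)^2\le C_MN(f)^2,\qquad
    N(f)^2\le\|f\|^2+\sum_{x\ne y,\ (x|y)=0}f(x,y)^2,\label{E:Pairs}\\
    f_1*f_2*f_3(e)\le C\,N(f_1)N(f_2)N(f_3).\label{E:Triangle}
  \end{gather}
\end{lemma}
\begin{proof}
  The pairs with $x^{-1}y=g$ and $(x|y)\le M$ correspond to the points
  $p=x^{-1}$ with $(e|g)_p\le M$. There are at least $1+|g|$ of them, and at
  most $C_M(1+|g|)$ by (H2). This proves \eqref{E:Pairs}.

  Next, translate each triple $(e,y,z)$ so that one of its $M_0$-centers moves
  to $e$. We see that $f_1*f_2*f_3(e)$ is at most the sum of
  $f_1(x,y)f_2(y,z)f_3(z,x)$ over the triples having $e$ as an $M_0$-center. Now
  \eqref{E:Triangle} follows from \eqref{E:Pairs} and the inequality
  \begin{align}\label{E:HS}
    \sum_{x,y,z}|A_1(x,y)A_2(y,z)A_3(z,x)|\le\prod_{i=1}^3\|A_i\|_{\ell^2(\Gamma\times\Gamma)},
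  \end{align}
  which is a consequence of Cauchy--Schwarz.
\end{proof}

\begin{lemma}\label{L:Apriori}
  For $r<1$ and $k\ge1$, we have $N(G^{*k})<\infty$. On the other hand,
  $\|G_1^{*k}\|=\infty$ for all large $k$.
\end{lemma}
\begin{proof}
  Let $\tilde\nu(g)=|g|^{1/2}\nu(g)$ and $A=\|\tilde\nu\|_{\ell^1}$. Since
  $|\cdot|^{1/2}$ is subadditive,
  \begin{align*}
    |\cdot|^{1/2}\,\nu^n\le\sum_{i=0}^{n-1}\nu^i*\tilde\nu*\nu^{n-1-i},
    \quad\text{hence}\quad\big\||\cdot|^{1/2}\nu^n\big\|_\op\le An.
  \end{align*}
  The first claim follows, because $G^{*k}=\sum_n\binom{n+k-1}{k-1}r^n\nu^n$.

  The same bound shows that the part of $\nu^n$ outside the ball of radius
  $(2An)^2$ has operator norm at most $1/2$. Since $\|\nu^n\|_\op=1$, (P1) gives
  $\nu^{2n}(e)=\|\nu^n\|^2\ge cn^{-4a}$. Therefore
  $\|G_1^{*k}\|^2=\sum_n\binom{n+2k-1}{2k-1}\nu^n(e)$ is infinite for large $k$.
\end{proof}

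\section{Mass of the Green function in one direction}\label{S:Shadow}

The following quantity measures how far the mass of a function can follow a
single geodesic.

\begin{definition}\label{D:Xi}
  For a nonzero function $f\ge0$ with $N(f)<\infty$, let $\Xi(f)$ be the
  smallest number $\Xi\ge1$ such that
  \begin{align*}
    \sum_{x:\,(x|g)\ge t}f(x)^2\le\frac{\Xi}{t}\,\|f\|^2
    \quad\text{for all $g\in\Gamma$ and $t>0$.}
  \end{align*}
\end{definition}

Since $(x|g)\le|x|$, we always have
\begin{align}\label{E:Xi-trivial}
  \Xi(f)\le N(f)^2/\|f\|^2.
\end{align}
For the Green function we can gain a further factor $\eta$. The proof rests on a
coarse form of the fact that two short periods of a long word are compatible
(compare \cite{FW65}).

\begin{proposition}\label{P:Shadow}
  It holds that $\Xi(G)\le C\,N(G)^2/\eta^2$.
\end{proposition}
\begin{proof}
  We first show that
  \begin{align}\label{E:N-lower}
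    \eta^2\le C\,N(G)^2.
  \end{align}
  For each pair $(y,x)$, choose $u$ by (H4) so that $h=yux$ has length at least
  $|y|+|x|$. Then $G(h)\ge cG(y)G(x)$ and $(e|h)_y\le k_0$. By (H2), each $h$
  comes from at most $C(1+|h|)$ pairs, which proves \eqref{E:N-lower}.

  In view of \eqref{E:N-lower}, it remains to prove that
  \begin{align}\label{E:Shadow}
    \eta\sum_{x\in E}G(x)^2\le\frac Cn\,N(G)^2,\qquad E:=\{x:(x|g)\ge n\},
  \end{align}
  for all $g$ and all integers $n$ larger than a constant. We may assume that
  $E\ne\emptyset$. Let $\zeta_0=e,\dots,\zeta_n$ be the first vertices of
  $[e,g]$. For $x\in E$, the first $n+1$ vertices of $[e,x]$ are within $\delta$
  of these, and $(x|\zeta_n)\ge n-\delta$. Let $q$ be a large integer, to be
  chosen in Step~2. The constants $C_1$ and $C_2$ below do not depend on $q$,
  $n$ or $g$.

  \Step{Step 1. Attaching a second leg.}
  Let $Z$ be the set of $z$ with $\big||z|-q\big|\le k_0$ and
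  $(z|\zeta_n)\le k_0$. By (H4) applied to $\zeta_n^{-1}$ and $z'$, each $z'$ of
  length $q$ has a translate $uz'\in Z$ with $|u|\le k_0$. Hence $|Z|\to\infty$
  as $q\to\infty$, uniformly in $\zeta_n$. For $z\in Z$, set
  $Y_z=\{y:(y|z)\ge|z|-k_0\}$. By (H4) again, each $y'\in\Gamma$ has a translate
  $zuy'\in Y_z$ with $|u|\le k_0$. The Harnack inequality then gives
  \begin{align}\label{E:Yz}
    \sum_{y\in Y_z}G(y)^2\ge c_q\,\eta.
  \end{align}
  For $y\in Y_z$ and $x\in E$, we have
  $k_0\ge\min\{(z|y),(y|x),(x|\zeta_n)\}-2\delta$ by (H1). When $q$ and $n$ are
  large, this forces
  \begin{align}\label{E:Opposite}
    (y|x)\le k_0+2\delta.
  \end{align}

  Suppose that two pairs $(y,x)$ and $(y',x')$ in $Y_z\times E$ satisfy
  \begin{align}\label{E:Collision}
    y^{-1}x=y'^{-1}x'\quad\text{and}\quad t:=|y'|-|y|\in[q,n/2].
  \end{align}
  Put $\tau=yy'^{-1}$. The paths $[y,e]\cup[e,x]$ and $\tau([y',e]\cup[e,x'])$
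  both go from $y$ to $x$. By \eqref{E:Opposite} and (H2), they stay a bounded
  distance apart. Comparing them at the times $|y'|+i$, we get
  \begin{align}\label{E:Shift}
    d(\tau\zeta_i,\zeta_{t+i})\le C_1\quad\text{for $0\le i\le n/2$.}
  \end{align}
  The vertex of $[e,y']$ at distance $q$ from $e$ is within $5k_0+\delta$ of
  $z$. So comparing the two paths at time $|y'|-q$ gives
  \begin{align}\label{E:Marker}
    d(z,\tau^{-1}\zeta_{t-q})\le C_2.
  \end{align}

  \Step{Step 2. Choice of $q$ and $z$.}
  Call $(\tau,t)$ a \textit{shift} if $q\le t\le n/2$ and \eqref{E:Shift} holds,
  and call $\tau^{-1}\zeta_{t-q}$ its \textit{marker}. Let $(\tau,t)$ and
  $(\tau',t')$ be shifts with markers $p$ and $p'$. By \eqref{E:Shift}, both
  $\tau'\tau$ and $\tau\tau'$ are within $2C_1$ of $\zeta_{t+t'}$, and both
  $\tau'\tau p$ and $\tau\tau'p'$ are within $C_1$ of $\zeta_{t+t'-q}$. Hence
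  $v=(\tau'\tau)^{-1}\tau\tau'$ satisfies
  \begin{align*}
    |v|\le4C_1\quad\text{and}\quad d(p,vp')\le2C_1.
  \end{align*}
  Keeping $p'$ fixed, we see that the number of markers is bounded independently
  of $q$, $n$ and $g$. We can thus fix $q$, depending only on the Cayley graph,
  so that some $z\in Z$ is at distance more than $C_2$ from all markers. For
  this $z$, \eqref{E:Marker} is impossible, and so is \eqref{E:Collision}.

  \Step{Step 3. Counting.}
  Fix $h$, and consider the pairs $(y,x)\in Y_z\times E$ with $y^{-1}x=h$. If
  there are any, \eqref{E:Opposite} and $|x|\ge n$ give $|y|\le|h|$ and
  $|h|\ge n/2$. By Step~2, two values of $|y|$ differ by less than $q$ or by
  more than $n/2$. So there are at most $4q|h|/n$ such values. By (H2), each of
  them accounts for a bounded number of pairs. Using \eqref{E:Yz} and
  \eqref{E:Super}, we conclude that
  \begin{align*}
    \eta\sum_{x\in E}G(x)^2\le C\sum_{y\in Y_z,\,x\in E}G(y^{-1}x)^2
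    \le\frac Cn\sum_h|h|\,G(h)^2.
  \end{align*}
  This proves \eqref{E:Shadow}.
\end{proof}

A bound on $\Xi(f)$ makes distant translates of $f$ almost orthogonal.

\begin{lemma}\label{L:Gram}
  Let $f$ be as in Definition~\ref{D:Xi}, let $\ell\ge1$, and let
  $a_0,\dots,a_\ell\in\Gamma$ satisfy $d(a_i,a_j)\ge|i-j|$. Then the functions
  $f_i=f(a_i,\cdot)$ satisfy
  \begin{align*}
    \sum_{i,j=0}^\ell\langle f_i,f_j\rangle^2\le C\,\|f\|^4\,\ell\,\big(\Xi(f)\wedge\ell\big).
  \end{align*}
\end{lemma}

This lemma is proved in Appendix~\ref{S:Gram}.

\section{The Green function across a cut}\label{S:Cut}

Our goal in this section is the following proposition.

\begin{proposition}\label{P:Cut}
  The Green function has the following properties.
  \begin{enumerate}
    \item $N(G)\le C\eta$ and $\Xi(G)\le C$.
    \item Let $L,R\subset\Gamma$ satisfy $\de(L,R)>0$, and let $\theta>0$. Then
      there is a finitely supported function $Q$ on $\Gamma\times\Gamma$,
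      independent of $r$, such that
      \begin{align*}
        \Big\|G(x,y)-r\sum_{a,b}G(x,a)Q(a,b)G(b,y)\Big\|_{\ell^2(L\times R)}\le\theta\,\eta.
      \end{align*}
    \item $\eta(r)\to\infty$ as $r\uparrow1$.
  \end{enumerate}
\end{proposition}

Let $L,R\subset\Gamma$ satisfy $\de(L,R)\ge\sigma>0$, and define
\begin{align*}
  w(x):=\min\Big\{1,\ \frac3\sigma\Big(\de(x,L)-\frac\sigma3\Big)^+\Big\}.
\end{align*}
This function is $(3/\sigma)$-Lipschitz. It equals $0$ within $\sigma/3$ of $L$
and $1$ within $\sigma/3$ of $R$. Let $P$ be the operator with kernel
$\nu(x,y)$, so that $G=(1-rP)^{-1}$ as an operator. Then
$Gw-wG=rG(Pw-wP)G$. By the Leibniz rule, for $x\in L$ and $y\in R$,
\begin{align}\label{E:Commutator}
  G^{*k}(x,y)=r\sum_{\substack{p,q\ge1\\p+q=k+1}}\ \sum_{\gamma\ne e}\nu(\gamma)
  \sum_a\big(w(a\gamma)-w(a)\big)\,G^{*p}(x,a)\,G^{*q}(a\gamma,y).
\end{align}
The sums converge absolutely, since all the kernels are nonnegative and define
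bounded operators.

For each $\gamma\ne e$, fix a geodesic $\gamma_0=e,\dots,\gamma_\ell=\gamma$,
where $\ell=|\gamma|$. We sort the jumps from $a$ to $a\gamma$ by their distance
to $e$. For $j\ge0$ and functions $f,f'$, set
\begin{align*}
  T_{\gamma,j}(x,y):=\sum_{a:\ \min_i|a\gamma_i|=j}|w(a\gamma)-w(a)|\,f(x,a)\,f'(a\gamma,y).
\end{align*}

\begin{lemma}\label{L:Jump}
  Let $f$ and $f'$ be symmetric and as in Definition~\ref{D:Xi}. Then
  \begin{align*}
    \|T_{\gamma,j}\|_{\ell^2(L\times R)}\le C_\sigma\,e^{-\varepsilon j}\,\|f\|\,\|f'\|\,
    \ell^{1/2}\big(\Xi(f)\wedge\ell\big)^{1/4}\big(\Xi(f')\wedge\ell\big)^{1/4}.
  \end{align*}
\end{lemma}
\begin{proof}
  For each $a$ in the sum, put $b=a\gamma$, choose $i=i(a)$ with
  $|a\gamma_i|=j$, and put $v=a\gamma_i$. Then $a=va_i$ and $b=vb_i$, where
  $a_i=\gamma_i^{-1}$ has length $i$ and $b_i=\gamma_i^{-1}\gamma$ has length
  $\ell-i$. By (H1) and (H5),
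  \begin{align}\label{E:Small}
    \de(a,b)\le e^{-\varepsilon(j-\delta)}.
  \end{align}
  Fix $j_0$ such that $e^{-\varepsilon(j_0-\delta)}\le\sigma/6$.

  \Step{Case I: $j\le j_0$.}
  There are at most $C_\sigma$ possible points $v$. For each of them, the kernel
  $\sum_{i=0}^\ell f(va_i,x)f'(vb_i,y)$ has squared $\ell^2(\Gamma\times\Gamma)$
  norm
  \begin{align*}
    \sum_{i,i'}\big\langle f(a_i,\cdot),f(a_{i'},\cdot)\big\rangle\,
    \big\langle f'(b_i,\cdot),f'(b_{i'},\cdot)\big\rangle.
  \end{align*}
  Because of their lengths, both $(a_i)$ and $(b_i)$ satisfy the hypothesis of
  Lemma~\ref{L:Gram}. That lemma and Cauchy--Schwarz give the claim.

  \Step{Case II: $j>j_0$.}
  Let $\mathcal{A}$ be the set of $a$ in the sum with $w(a)\ne w(b)$. For
  $a\in\mathcal{A}$, \eqref{E:Small} shows that $a$ and $b$ are at
  $\de$-distance at least $\sigma/6$ from $L\cup R$. Hence $(x|a)\le C_\sigma$
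  for $x\in L$. Since $v$ is a closest vertex to $e$ on a geodesic from $a$ to
  $b$, the last part of (H1) gives $(a|e)_v\le\delta+1$. Therefore
  \begin{align*}
    i+j-C\le|a|\le i+j\quad\text{and}\quad d(a,x)\ge i+j+|x|-C_\sigma.
  \end{align*}
  It follows that $h=a^{-1}x=\gamma_iv^{-1}x$ satisfies
  $(h|\gamma_i)\ge i-C_\sigma$. Moreover, $(e|h)_{a^{-1}}=(a|x)\le C_\sigma$. So
  by (H2), given $h$, $i$ and $j$, there are at most $C_\sigma$ possible pairs
  $(a,x)$. Definition~\ref{D:Xi} now yields
  \begin{align*}
    \sum_{x\in L}\sum_{a\in\mathcal{A}}f(x,a)^2
    \le C_\sigma\|f\|^2\sum_{i=0}^\ell\Big(1\wedge\frac{\Xi(f)}{1+i}\Big)
    \le C_\sigma\|f\|^2\,\ell^{1/2}\big(\Xi(f)\wedge\ell\big)^{1/2}.
  \end{align*}
  The same argument, with $\ell-i$ in place of $i$, gives the corresponding
  bound for $\sum_{y\in R}\sum_{a\in\mathcal{A}}f'(a\gamma,y)^2$. Finally,
  $|w(b)-w(a)|\le C_\sigma e^{-\varepsilon j}$ by \eqref{E:Small}, and we
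  conclude by Cauchy--Schwarz in $a$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:Cut}]
  Cover $\Gamma$ by finitely many sets of $\de$-diameter at most $1/8$. A pair
  $x\ne y$ with $(x|y)=0$ has $\de(x,y)\ge1/2$. It therefore lies in a product
  $L\times R$ of two of these sets with $\de(L,R)\ge1/4$. Write
  $n_k=\|G^{*k}\|$, $N_k=N(G^{*k})$ and $\Xi_k=\Xi(G^{*k})$. These numbers are
  at least $1$, and they are finite by Lemma~\ref{L:Apriori}. Combining
  \eqref{E:Pairs}, \eqref{E:Commutator} and Lemma~\ref{L:Jump}, we obtain
  \begin{align}\label{E:Recursion}
    N_k\le n_k+C\sum_{p+q=k+1}n_pn_q\sum_\gamma\nu(\gamma)|\gamma|^{1/2}
    (\Xi_p\wedge|\gamma|)^{1/4}(\Xi_q\wedge|\gamma|)^{1/4}.
  \end{align}

  \Step{Step 1. Proof of part (1).}
  Let $X=N_1/\eta$. Proposition~\ref{P:Shadow} says that $\Xi_1\le CX^2$. Thus
  \eqref{E:Recursion} with $k=1$ gives
  \begin{align*}
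    X\le1+C\sum_\gamma\nu(\gamma)|\gamma|^{1/2}\big(X\wedge|\gamma|^{1/2}\big).
  \end{align*}
  By Assumption~\ref{A:Moment} and dominated convergence, the right-hand side is
  $o(X)$ as $X\to\infty$. Hence $X$ is bounded uniformly in $r$, and so is
  $\Xi_1$.

  \Step{Step 2. Proof of part (2).}
  In \eqref{E:Commutator} with $k=1$, keep the terms with $|\gamma|\le n$ and
  $\min_i|a\gamma_i|\le n$. There are finitely many, and they define $Q$. By
  Lemma~\ref{L:Jump} and part (1), the remainder has norm at most
  \begin{align*}
    C_\sigma\,\eta\sum_{(\gamma,j):\ |\gamma|\vee j>n}\nu(\gamma)|\gamma|^{1/2}e^{-\varepsilon j},
  \end{align*}
  which is less than $\theta\eta$ for large $n$.

  \Step{Step 3. Proof of part (3).}
  The function $\eta$ is increasing. Suppose that it is bounded. We show by
  induction that each $N_k$ is then bounded in $r$, which contradicts
  Lemma~\ref{L:Apriori}. The case $k=1$ is part (1). Let $k\ge2$, and assume
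  that $N_1,\dots,N_{k-1}$ are bounded. By \eqref{E:Xi-trivial}, we have
  $n_p\Xi_p^{1/4}\le(n_pN_p)^{1/2}$. So \eqref{E:Recursion} gives
  \begin{align*}
    N_k\le n_k+C_k(n_kN_k)^{1/2}+C_k,\quad\text{whence}\quad N_k\le C_kn_k.
  \end{align*}
  On the other hand, by \eqref{E:Triangle},
  \begin{align*}
    n_k^2=G^{*k}*G^{*(k-1)}*G(e)\le CN_kN_{k-1}N_1\le C_kn_k.
  \end{align*}
  Hence $n_k$ and $N_k$ are bounded, which completes the induction.
\end{proof}

\section{The boundary measure}\label{S:Measure}

Let $\mathcal{M}$ be the set of quasi-invariant probability measures $m$ on
$\partial\Gamma$ with $\sum_g\nu(g)\Phi_m(g)=1$. Since
$\Phi_m(g)=\langle\pi_m(g)1,1\rangle$, (P2) shows that every quasi-invariant
probability measure satisfies
\begin{align}\label{E:Tempered}
  \sum_g\nu^n(g)\Phi_m(g)\le1\quad\text{for all $n\ge1$.}
\end{align}
For $a,b\in\Gamma$, define measures on $\Gb$ by
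\begin{align*}
  m_r^{a,b}:=\frac1{\eta}\sum_{x\in\Gamma}G(a,x)G(b,x)\,\delta_x
  \quad\text{and}\quad m_r:=m_r^{e,e}.
\end{align*}
They have mass at most $1$, and $m_r^{a,a}=am_r$ is a probability measure.

\begin{proposition}\label{P:Measure}
  The set $\mathcal{M}$ has exactly one element $m$. For all $a,b\in\Gamma$, as
  $r\uparrow1$,
  \begin{align}\label{E:Weak}
    m_r^{a,b}\longrightarrow\Big(\frac{\ud\,am}{\ud m}\,\frac{\ud\,bm}{\ud m}\Big)^{1/2}m
    \quad\text{weakly on $\Gb$.}
  \end{align}
  In particular, $G*G(g)/\eta\to\Phi_m(g)$ for every $g\in\Gamma$.
\end{proposition}
\begin{proof}
  Take any sequence $r\uparrow1$ along which each $m_r^{a,b}$ has a limit
  $m^{a,b}$, and put $m=m^{e,e}$. By compactness, it is enough to show that
  \eqref{E:Weak} holds along this sequence and that $\mathcal{M}=\{m\}$.

  \Step{Step 1. The limit belongs to $\mathcal{M}$.}
  Since $\eta\to\infty$ and $G_1$ is finite, $m$ is carried by $\partial\Gamma$.
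  It is quasi-invariant by the Harnack inequality. For every $t>0$ we have
  $2m_r^{a,b}\le t\,am_r+t^{-1}bm_r$. Passing to the limit, taking densities and
  optimizing over rational $t$, we get
  \begin{align}\label{E:Weak-upper}
    m^{a,b}\le\Big(\frac{\ud\,am}{\ud m}\,\frac{\ud\,bm}{\ud m}\Big)^{1/2}m.
  \end{align}
  The two sides have masses $\phi(a^{-1}b)$ and $\Phi_m(a^{-1}b)$, where
  $\phi=\lim G*G/\eta$. For fixed $n$, we have $\|r^n\nu^n*G-G\|\le n$, so that
  $r^n\langle\nu^n*G,G\rangle=\eta+O(\eta^{1/2})$. Since $0\le G*G/\eta\le1$,
  dominated convergence gives $\sum_g\nu^n(g)\phi(g)=1$. Comparing with
  \eqref{E:Tempered}, we find that $\phi=\Phi_m$ on the support of every
  $\nu^n$, that is, everywhere. Hence $m\in\mathcal{M}$, and
  \eqref{E:Weak-upper} is an equality.

  \Step{Step 2. A lower bound for shadows.}
  Let $\lambda\in\mathcal{M}$. The contraction $\pi_\lambda(\nu)$ satisfies
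  $\langle\pi_\lambda(\nu)1,1\rangle=1$, so $\pi_\lambda(\nu)1=1$. Applying
  $\pi_\lambda(g)$, we see that \eqref{E:Harmonic} applies to
  $h(g)=(\ud\,g\lambda/\ud\lambda)^{1/2}(\xi)$ for almost every $\xi$. Thus
  \begin{align*}
    G_1(x)^2\,x\lambda\le G_1(e)^2\,\lambda\quad\text{for all $x\in\Gamma$.}
  \end{align*}
  Since $\lambda$ is not a point mass, there is $\sigma>0$ such that every
  $\de$-ball of radius $\sigma$ has $\lambda$-measure at most $1-\sigma$. Define
  the shadow
  $\mathcal{O}(x)=\{\xi\in\partial\Gamma:\de(x^{-1}\xi,x^{-1})>\sigma\}$. Then
  $x\lambda(\mathcal{O}(x))\ge\sigma$, and hence
  \begin{align}\label{E:Shadow-lower}
    G_1(x)^2\le C_\lambda\,\lambda(\mathcal{O}(x)).
  \end{align}
  If $\xi\in\mathcal{O}(x)$ and $y\in\Gamma$ is close enough to $\xi$, then
  $(e|y)_x\le C_\lambda$ by (H5). This has two consequences. First,
  $\de(x,\xi)\le C_\lambda e^{-\varepsilon|x|}$. Second, by (H2), each $\xi$
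  lies in at most $C_\lambda$ shadows of points of a given length.

  \Step{Step 3. The limit is absolutely continuous with respect to $\lambda$.}
  Let $K\subset\partial\Gamma$ be compact with $\lambda(K)=0$, and let $U_s$ be
  its open $s$-neighborhood in $\Gb$. By Step~2, for all large $n$,
  \begin{align*}
    \sum_{x\in U_s,\ |x|=n}G_1(x)^2\le C_\lambda\,\lambda(U_{2s}).
  \end{align*}
  We use this bound for $n\le T\eta$, where $T>0$ is fixed. The finitely many
  small values of $n$ contribute $o(1)$ to $m_r(U_s)$. The points with
  $|x|>T\eta$ have $m_r$-measure at most $N(G)^2/(T\eta^2)\le C/T$, by
  Proposition~\ref{P:Cut}(1). Therefore
  \begin{align*}
    m(K)\le\liminf m_r(U_s)\le C_\lambda T\lambda(U_{2s})+C/T.
  \end{align*}
  Letting $s\to0$ and then $T\to\infty$ gives $m(K)=0$. By inner regularity,
  $m\ll\lambda$.

  \Step{Step 4. Uniqueness.}
  Suppose that $\lambda_1\ne\lambda_2$ belong to $\mathcal{M}$. Put
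  $\lambda=(\lambda_1+\lambda_2)/2$, and write $\lambda_1=2u\lambda$ and
  $u_g=u\circ g^{-1}$. Then
  \begin{align*}
    \frac{\Phi_{\lambda_1}(g)+\Phi_{\lambda_2}(g)}2
    =\int\Big(\sqrt{uu_g}+\sqrt{(1-u)(1-u_g)}\Big)
    \Big(\frac{\ud\,g\lambda}{\ud\lambda}\Big)^{1/2}\ud\lambda\le\Phi_\lambda(g),
  \end{align*}
  with equality only if $u=u_g$ almost everywhere. By \eqref{E:Tempered},
  equality holds on the support of $\nu$. So $\lambda\in\mathcal{M}$, and $u$ is
  $\Gamma$-invariant. The invariant sets $\{u>1/2\}$ and $\{u<1/2\}$ both have
  positive measure. Integrating the identity $\pi_\lambda(\nu)1=1$ over each of
  them shows that the two normalized restrictions of $\lambda$ belong to
  $\mathcal{M}$. They are mutually singular, which contradicts Step~3.
\end{proof}

\section{Proof of Theorem~\ref{T:Main}}\label{S:Main}

We can now make \eqref{E:Heuristic} rigorous.

\begin{proposition}\label{P:Triple}
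  As $r\uparrow1$, the ratio $G^{*3}(e)/\eta^3$ converges to a limit
  $\Lambda\in(0,\infty)$.
\end{proposition}
\begin{proof}
  For $\mathbf{x}\in\Gb^3$, let $\Delta(\mathbf{x})$ be the smallest of the
  three mutual $\de$-distances. For a function $\chi$ on $\Gb^3$, put
  \begin{align*}
    \Lambda_r(\chi):=\eta^{-3}\sum_{x,y,z\in\Gamma}\chi(x,y,z)\,G(x,y)G(y,z)G(z,x).
  \end{align*}
  By \eqref{E:Pairs}, \eqref{E:HS} and Proposition~\ref{P:Cut}(1),
  \begin{align}\label{E:Bounded}
    |\Lambda_r(\chi)|\le C_\sigma\sup|\chi|
    \quad\text{if $\chi$ is supported in $\{\Delta\ge\sigma\}$.}
  \end{align}

  \Step{Step 1. Convergence for continuous $\chi$ supported in $\{\Delta\ge\sigma\}$.}
  Using a fine partition of unity on $\Gb$, we approximate $\chi$ uniformly by
  linear combinations of products $F_1(x)F_2(y)F_3(z)$. Here the $F_i$ are
  continuous, and their supports are at mutual distance at least $\sigma/2$. By
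  \eqref{E:Bounded}, it is enough to treat one such product.

  Replace each of the three Green functions by its approximation from
  Proposition~\ref{P:Cut}(2), with $\theta\le1$. By \eqref{E:HS}, this changes
  $\Lambda_r$ by $O(\theta)$, uniformly in $r$. What remains is $r^3$ times a
  fixed finite linear combination of terms
  \begin{align*}
    \int F_1\,\ud m_r^{b_3,a_1}\int F_2\,\ud m_r^{b_1,a_2}\int F_3\,\ud m_r^{b_2,a_3}.
  \end{align*}
  These converge by Proposition~\ref{P:Measure}. Since $\theta$ is arbitrary,
  $\Lambda_r(\chi)$ converges.

  \Step{Step 2. Choice of $\chi$.}
  Let $\sigma=e^{-\varepsilon M_0}/4$, $\psi=(\Delta-\sigma)^+$ and
  $\Psi(\mathbf{x})=\sum_g\psi(g\mathbf{x})$. Fix $s>0$. If some $\mathbf{x}$
  satisfies $\Delta(\mathbf{x})>s$ and $\psi(g\mathbf{x})>0$, then so does some
  $\mathbf{x}\in\Gamma^3$. Both $e$ and $g^{-1}$ are $C_s$-centers of this
  triple, so $|g|$ is bounded by (H3). Thus $\Psi$ is a locally finite sum on
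  $\{\Delta>0\}$, and it is continuous there. By (H3) and (H5), $\Psi\ge\sigma$
  on triples of distinct points of $\Gamma$, and hence on all of $\{\Delta>0\}$.

  It follows that $\chi=\psi/\Psi$, extended by zero, is continuous and
  supported in $\{\Delta\ge\sigma\}$. Its translates sum to $1$ on
  $\{\Delta>0\}$. The action of $\Gamma$ on $\Gamma^3$ is free, and the triples
  with a repeated point contribute at most $3G(e)\eta$ to $G^{*3}(e)$. Therefore
  \begin{align*}
    G^{*3}(e)/\eta^3=\Lambda_r(\chi)+O(\eta^{-2}),
  \end{align*}
  which converges to a finite limit $\Lambda$.

  By \eqref{E:Super}, we have $G(x,y)\ge cG(x)G(y)$, and so
  $\Lambda\ge c\int\chi\,\ud m^{\otimes3}$. This integral is positive, because
  $m$ has full support and $\chi$ is positive at some translate of any triple of
  distinct boundary points.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Main}]
  Part (1) is contained in Proposition~\ref{P:Measure}. For part (2), note that
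  $\frac{\ud}{\ud r}(rG)=G*G$. Hence $Y=r^2\eta$ satisfies $Y'=2rG^{*3}(e)$, and
  Proposition~\ref{P:Triple} gives $(Y^{-2})'\to-4\Lambda$. Since $Y^{-2}\to0$
  by Proposition~\ref{P:Cut}(3), we get $Y^{-2}\sim4\Lambda(1-r)$. Set
  $\kappa=(4\pi\Lambda)^{-1/2}$. Together with Proposition~\ref{P:Measure}, this
  yields
  \begin{align}\label{E:Singularity}
    G*G(g)\sim\sqrt\pi\,\kappa\,\Phi_m(g)\,(1-r)^{-1/2}\quad\text{for every $g$.}
  \end{align}

  Let $\Pi_+$ and $\Pi_-$ be the spectral projections of $P$ on $(0,1]$ and
  $[-1,0)$. For $v=\delta_e$ or $v=\delta_e+\delta_g$, the sequence
  $b_n=\langle P^n\Pi_+v,v\rangle$ is nonnegative and nonincreasing. By
  \eqref{E:Singularity},
  \begin{align*}
    \sum_n(n+1)b_nr^n=\langle(1-rP)^{-2}v,v\rangle+O(1)\sim\sqrt\pi\,\kappa\,c_v\,(1-r)^{-1/2},
  \end{align*}
  where $c_v=1$ or $c_v=2+2\Phi_m(g)$, respectively. Karamata's Tauberian
  theorem gives $\sum_{k\le n}(k+1)b_k\sim2\kappa c_vn^{1/2}$. Apply this to the
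  sums over $[(1-\theta)n,n]$ and $[n,(1+\theta)n]$, use the monotonicity of
  $b_k$, and let $\theta\to0$. We obtain $b_n\sim\kappa c_vn^{-3/2}$. By
  polarization and translation invariance,
  \begin{align}\label{E:Positive}
    \langle P^n\Pi_+\delta_e,\delta_g\rangle\sim\kappa\,\Phi_m(g)\,n^{-3/2}.
  \end{align}

  For $n\ge1$, we have
  $\nu^n(g)=\langle P^n(\Pi_++\Pi_-)\delta_e,\delta_g\rangle$, so it remains to
  treat $\Pi_-$. Suppose that $\nu^k(e)>0$ for some odd $k$. Every real unit
  vector $v$ satisfies
  \begin{align*}
    \langle P^kv,v\rangle\ge2\nu^k(e)-\langle P^k|v|,|v|\rangle\ge2\nu^k(e)-1.
  \end{align*}
  Hence $-1$ is not in the spectrum of $P$, and the contribution of $\Pi_-$ is
  exponentially small. This proves \eqref{E:LLT}.

  In the periodic case, there is a homomorphism $s:\Gamma\to\{\pm1\}$ equal to
  $-1$ on the support of $\mu$. Multiplication by $s$ conjugates $P$ to $-P$. So
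  the contribution of $\Pi_-$ is $(-1)^ns(g)$ times the left-hand side of
  \eqref{E:Positive}, which gives the factor $2$.
\end{proof}

\section{Optimality of the moment condition}\label{S:Sharp}

\begin{proof}[Proof of Theorem~\ref{T:Sharp}]
  Let $\lambda$ be the probability measure on $\mathbb{Z}\setminus\{0\}$ given
  by $\lambda(k)=c|k|^{-3/2}\log(2+|k|)$. It has all moments of order less than
  $1/2$. The function $1-\widehat\lambda$ vanishes only at $0\in[-\pi,\pi]$, and
  for small $|\theta|$,
  \begin{align*}
    1-\widehat\lambda(\theta)\ge c\,\theta^2\sum_{|k|\le1/|\theta|}k^2\lambda(k)
    \ge c\,|\theta|^{1/2}\log(1/|\theta|).
  \end{align*}
  Thus $(1-\widehat\lambda)^{-1}$ is square integrable. We have
  $1-r\widehat\lambda\ge r(1-\widehat\lambda)$, so Plancherel's theorem and
  monotone convergence show that $H=\sum_n\lambda^n$ belongs to
  $\ell^2(\mathbb{Z})$. Clearly $H\notin\ell^1(\mathbb{Z})$.

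  Let $\Gamma$ be freely generated by $a$ and $b$, and view $\lambda$ and $H$ as
  functions on $\langle a\rangle$. For $t\in(0,1)$, set
  \begin{alignat*}{2}
    F_1&=H/H(e),\qquad & A_1&=H(e)(\delta_e-\lambda),\\
    F_2(b^k)&=t^{|k|},\qquad & A_2&=\frac{(1+t^2)\delta_e-t(\delta_b+\delta_{b^{-1}})}{1-t^2}.
  \end{alignat*}
  Then $F_i*A_i=\delta_e$ for $i=1,2$. Define $F$ on $\Gamma$ by multiplying the
  values of $F_1$ and $F_2$ over the syllables of a reduced word. Choose $t$ so
  small that $(\|F_1\|^2-1)(\|F_2\|^2-1)<1$. Summing over the number of
  syllables, we see that $F\in\ell^2(\Gamma)$.

  The function $F*A_1$ vanishes on the words ending in $a^{\pm1}$ and equals $F$
  elsewhere. The same holds for $F*A_2$ with $b$ in place of $a$. Hence
  $F*(A_1+A_2)=F+\delta_e$. This can be written as
  \begin{align}\label{E:Example}
    sF=\delta_e+sF*\nu,
  \end{align}
  where
  \begin{align*}
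    s=H(e)+\frac{2t^2}{1-t^2}\quad\text{and}\quad
    \nu=\frac1s\Big(H(e)\lambda+\frac{t}{1-t^2}(\delta_b+\delta_{b^{-1}})\Big).
  \end{align*}
  Iterating \eqref{E:Example} gives $\sum_n\nu^n\le sF$. Therefore
  \begin{align}\label{E:Convergent}
    \sum_n(n+1)\nu^n(e)=\Big\|\sum_n\nu^n\Big\|^2<\infty,
  \end{align}
  and in particular $\|\nu\|_\op\le1$.

  If $\|\nu\|_\op<1$, then \eqref{E:Example} has only one solution in $\ell^2$.
  So $sF=\sum_n\nu^n$, and $\|F_1\|_\op\le\|F\|_\op<\infty$. A nonnegative
  bounded convolution kernel on $\mathbb{Z}$ is summable, which $F_1$ is not.
  Hence $\|\nu\|_\op=1$.

  The probability measure $\mu=\nu/\nu(\Gamma)$ is symmetric, generating and
  aperiodic. It has the required moments, and $\mu/\rho=\nu$. By the spectral
  theorem, $\nu^{2n}(e)$ is nonincreasing and $\nu^{2n+1}(e)\le\nu^{2n}(e)$.
  Thus \eqref{E:Convergent} implies $\nu^n(e)=o(n^{-2})$.
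\end{proof}

\appendix

\section{Proof of Lemma~\ref{L:Gram}}\label{S:Gram}

\begin{proof}[Proof of Lemma~\ref{L:Gram}]
  We may assume that $\|f\|=1$. Write $\Xi=\Xi(f)$ and $d_{ij}=d(a_i,a_j)$.
  Distances and diameters of sets of indices refer to $d_{ij}$. The bound
  $C\ell^2$ is trivial, so we prove the bound $C\ell\,\Xi$. Set
  $n_t=4\delta\,\Xi\,16^t$ for $t\ge0$. There are at most $C\ell\,\Xi$ pairs
  with $d_{ij}<2n_0$, so these pairs can be discarded.

  \Step{Step 1. An estimate for one cluster.}
  For $i\ne j$, let
  \begin{align*}
    H_{ij}=\{x:(x|a_j)_{a_i}\ge d_{ij}/2\}\quad\text{and}\quad
    A_{ij}=\langle f_i\one_{H_{ij}},f_j\rangle.
  \end{align*}
  Since $(x|a_j)_{a_i}+(x|a_i)_{a_j}=d_{ij}$, we have
  $\langle f_i,f_j\rangle\le A_{ij}+A_{ji}$. So it is enough to bound
  $\sum A_{ij}^2$. By Definition~\ref{D:Xi}, $A_{ij}^2\le2\Xi/d_{ij}$. Hence
  $\langle f_i,f_j\rangle\le C\,\Xi^{1/2}(1+|i-j|)^{-1/2}$ for all $i,j$. By
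  Schur's test, the Gram matrix of any set $B$ of indices has norm at most
  $C|B|\,\omega(B)$, where
  \begin{align*}
    \omega(B):=1\wedge(\Xi/|B|)^{1/2}.
  \end{align*}

  Suppose that $B$ has diameter at most $n_t$. Fix $i$, and let
  $B'=\{j\in B:d_{ij}\ge2n_t\}$. For $j,j'\in B'$, we have
  $(a_j|a_{j'})_{a_i}\ge n_t$. Fixing $j'$, we deduce from (H1) that all the
  sets $H_{ij}$ with $j\in B'$ lie in $H=\{x:(x|a_{j'})_{a_i}\ge n_t-\delta\}$.
  Therefore
  \begin{align}\label{E:Cluster}
    \sum_{j\in B'}A_{ij}^2\le\sum_{j\in B}\langle f_i\one_H,f_j\rangle^2
    \le C|B|\,\omega(B)\,\frac{\Xi}{n_t}.
  \end{align}

  Let $V_t(B)$ be the set of indices within $2n_{t+1}$ of $B$. Since
  $d_{ij}\ge|i-j|$, we have $|V_t(B)|\le Cn_t$. Let $\mathcal{P}_t$ be any
  partition of the indices into blocks of diameter at most $n_t$, and let
  $B_t(j)$ be the block containing $j$. Summing \eqref{E:Cluster} over
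  $B\in\mathcal{P}_t$ and $i\in V_t(B)$, we get
  \begin{align}\label{E:Scale}
    \sum_{2n_t\le d_{ij}<2n_{t+1}}A_{ij}^2\le C\,\Xi\sum_jq_t(j),
    \quad\text{where}\quad q_t(j):=\omega(B_t(j))\,\frac{|V_t(B_t(j))|}{n_t}.
  \end{align}

  \Step{Step 2. Construction of the partitions.}
  Let $\mathcal{P}_0$ and $\mathcal{P}_1$ consist of singletons. We build
  $\mathcal{P}_{t+2}$ from $\mathcal{P}_t$. Call $B\in\mathcal{P}_t$
  \textit{heavy} if $|V_t(B)|\ge4^t\,\Xi$. Let $W(B)$ be the union of the blocks
  of $\mathcal{P}_t$ that meet $V_t(B)$. Its diameter is at most $5n_{t+1}$.

  Choose a maximal family of heavy blocks $B$ whose sets $W(B)$ are pairwise
  disjoint. If a heavy block $B'$ lies in none of these sets, then by maximality
  $W(B')$ meets one of them, and we attach $B'$ to that one. The enlarged sets,
  together with the remaining blocks of $\mathcal{P}_t$, form
  $\mathcal{P}_{t+2}$. Its blocks have diameter at most $15n_{t+1}\le n_{t+2}$.
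  It is coarser than $\mathcal{P}_t$, and each heavy block of $\mathcal{P}_t$
  lies in a block of $\mathcal{P}_{t+2}$ with at least $4^t\,\Xi$ elements.

  \Step{Step 3. Summation over the scales.}
  Fix $j$ and a parity of $t$. If $B_t(j)$ is not heavy, then $q_t(j)\le4^{-t}$.
  Let $t_1<t_2<\cdots$ be the values of $t$ of this parity for which $B_t(j)$ is
  heavy. We have $q_{t_1}(j)\le C$. By Step~2,
  $|B_{t_{k+1}}(j)|\ge4^{t_k}\Xi$, so that $q_{t_{k+1}}(j)\le C2^{-t_k}$. Hence
  $\sum_tq_t(j)\le C$. Summing \eqref{E:Scale} over $t$ finishes the proof.
\end{proof}

\end{document}
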